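\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmm}[thrm]{Lemma}
\newtheorem{crllr}[thrm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmrk}[thrm]{Remark}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\re}{Re}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ub}{\overline{u}}
\newcommand{\Bb}{\overline{B}}
\newcommand{\yb}{\overline{y}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cR}{\mathscr{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\reach}{\rightsquigarrow}

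\begin{document}
\title{Controllability of three-dimensional MHD flows driven only by a localized mechanical force}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that viscous and resistive magnetohydrodynamic flows on $\T^3$, and on every closed oriented Riemannian three-manifold, are globally controllable in any time with no control in the induction equation. A body force that is supported in an arbitrary open set $\omega$ and takes values in a fixed finite-dimensional space steers each state with nonzero magnetic field approximately to each state with the same magnetic flux. If the force is only required to be supported in $\omega$, every trajectory with nonzero magnetic field and the same flux is reached exactly. These conditions are necessary, and both statements are false in two dimensions.

The proof builds on the flushing, stirring, and time reversal mechanism that Rissel (arXiv:2506.19764) designed for the planar Boussinesq system. We use it to reset the velocity while the magnetic field is returned unchanged. Helical waves then supply the missing magnetic control through the $\alpha$-effect, and an iteration on shrinking time intervals removes the final error.
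\end{abstract}

{\small\noindent\textbf{MSC2020}: 93B05, 76W05 (primary); 35Q35, 93C10 (secondary)\\
\textbf{Keywords}: magnetohydrodynamics, dynamo, global controllability, indirect controllability, finite-dimensional controls, localized controls}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $M$ be a smooth, closed, connected, oriented Riemannian three-manifold, for instance the flat torus $\T^3$, and let $\omega\subset M$ be open and nonempty. This article asks to what extent the magnetic field of a conducting fluid in $M$ can be prescribed by mechanical stirring in $\omega$. The velocity $u$, the magnetic field $B$, and the total pressure $p$ obey in $M\times(0,T)$ the magnetohydrodynamic (MHD) system
\begin{equation}\label{MHD}
\begin{gathered}
\partial_t u-\nu\Delta u+\nabla_u u-\nabla_B B+\nabla p=f+\xi,\\
\partial_t B-\kappa\Delta B=\curl(u\times B),\qquad \dv u=\dv B=0,\\
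u(\cdot,0)=u_0,\qquad B(\cdot,0)=B_0.
\end{gathered}
\end{equation}
Here $\nu>0$ is the viscosity, $\kappa>0$ is the resistivity, $f=f(x)$ is a given smooth force, and the control $\xi$ is supported in $\omega$. On $\T^3$, the covariant derivative $\nabla_uB$ is $(u\cdot\nabla)B$.

The second line of \eqref{MHD}, the induction equation, contains no control and is linear and homogeneous in $B$. Two obstructions follow. The magnetic flux through each closed surface is conserved, and $B$ vanishes identically either at all times or at none. The question is whether there are others. It is a control version of the dynamo problem: the flow must turn an arbitrarily weak seed field into a prescribed field, against Ohmic dissipation and the Lorentz force.

To our knowledge, all controllability results for three-dimensional MHD, local or global, use a second control that acts on the magnetic field; see \cite{BHPS,HPS,Badra,Galan,RW}. This control has been removed in a local result for planar flows \cite{TYY}. We show that in three dimensions it can be removed globally, and that the two obstructions above are the only ones.

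\subsection*{Notation}

\paragraph{Function spaces.} On vector fields, $\Delta=\nabla\dv-\curl\curl$ is the Hodge Laplacian and $\Lambda=(1-\Delta)^{1/2}$. The Sobolev space $H^s$ of vector fields has the norm $\|v\|_s=\|\Lambda^sv\|_{L^2}$, and $\langle\cdot,\cdot\rangle$ is the $L^2$ pairing. We write $V^s$ for the divergence-free elements of $H^s$ and $X^s=V^s\times V^s$, where $s=\infty$ means smooth. The smooth vector fields with compact support in $\omega$ form the space $\mathscr{D}(\omega)$. We abbreviate $L^p(I;H^s)$ by $L^pH^s$ when the time interval $I$ is clear, and $\lesssim$ hides a constant factor.

\paragraph{Projections.} Let $P$ be the Leray projection onto $V^0$ and $\Pi$ the orthogonal projection onto the harmonic fields. The field $\Pi B$ encodes the fluxes of $B$; on $\T^3$ it is the average. By Hodge theory, each $b\in V^\infty$ with $\Pi b=0$ is the curl of a smooth field and satisfies $\|b\|_0\lesssim\|\curl b\|_0$. In particular, $\Pi B$ is constant in time for solutions of \eqref{MHD}.

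\paragraph{Flow maps.} The flow of $U\in V^\infty$ is denoted by $\Phi^U_t$. For divergence-free $b$, one has $\curl(U\times b)=-[U,b]=\nabla_bU-\nabla_Ub$, and the push-forward $(\Phi^U_t)_*b_0$ solves $\partial_tb+[U,b]=0$. A diffeomorphism $\Phi$ acts on covectors by $\widehat\Phi(x,k)=(\Phi(x),(d\Phi_x)^{-\top}k)$.

\paragraph{Solutions.} A solution of \eqref{MHD} on $[0,T]$ always means a strong solution $(u,B)\in C^0([0,T];X^2)\cap L^2((0,T);X^3)$. Its existence up to time $T$ is part of the assertions below. The condition $B\neq0$ means that $B$ is not the zero field.

\subsection{Main results}

The first theorem gives approximate controllability by finitely many fixed actuators.

\begin{thrm}\label{thm:approx}
There is a finite-dimensional space $\cF\subset\mathscr{D}(\omega)$, depending only on $M$ and $\omega$, with the following property. Let $\nu,\kappa,T,\eps>0$, let $f$ be smooth, let $m\geq2$ be an integer, and let
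\[
(u_0,B_0)\in X^2,\qquad (u_1,B_1)\in X^m,\qquad B_0\neq0,\qquad \Pi B_0=\Pi B_1.
\]
Then there is $\xi\in L^2((0,T);\cF)$ such that the solution of \eqref{MHD} exists on $[0,T]$ and
\[
\|u(\cdot,T)-u_1\|_m+\|B(\cdot,T)-B_1\|_m<\eps.
\]
\end{thrm}

The second theorem determines which trajectories can be reached exactly.

\begin{thrm}\label{thm:exact}
Let $\nu,\kappa,T>0$, let $f$ be smooth, and let $(u_0,B_0)\in X^2$ with $B_0\neq0$. Let $(\ub,\Bb)$ be a solution of \eqref{MHD} on $[0,T]$ with $\xi=0$ and initial state $(\ub_0,\Bb_0)\in X^2$. The following statements are equivalent.
\begin{enumerate}
\item[(i)] There is $\xi\in L^2((0,T);H^1)$, supported in $\omega$, such that the solution issued from $(u_0,B_0)$ exists on $[0,T]$ and satisfies $(u,B)(\cdot,T)=(\ub,\Bb)(\cdot,T)$.
\item[(ii)] $\Bb_0\neq0$ and $\Pi\Bb_0=\Pi B_0$.
\end{enumerate}
\end{thrm}

Section~\ref{sec:prelim} collects known tools. Section~\ref{sec:euler} treats linearized Euler equations, and Section~\ref{sec:induction} treats the induction equation with the velocity as control. Theorems~\ref{thm:approx} and~\ref{thm:exact} are concluded in Sections~\ref{sec:nonlinear} and~\ref{sec:exact}.

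\begin{rmrk}
Three dimensions and positive resistivity are both needed. On $\T^2$, a magnetic field of zero average is $\nabla^\perp\psi$, where $\psi$ solves a convection diffusion equation. No velocity can increase $\|\psi\|_{L^2}$ (Zeldovich's argument \cite{Zeldovich}), so both theorems fail. In three dimensions with $\kappa=0$, the helicity $\langle A,\curl A\rangle$ of $B=\curl A$ is conserved.
\end{rmrk}

\begin{rmrk}\label{rem:linear}
Even for nearby initial states, Theorem~\ref{thm:exact} does not follow by linearizing around the target. Take $M=\T^3$, $f=0$, and $(\ub,\Bb)=(0,e_3)$. The linearized induction equation is $\partial_tb-\kappa\Delta b=\partial_3v$, so the $x_3$-average of $b$ does not depend on the control.
\end{rmrk}

\begin{rmrk}
The dimension of $\cF$ comes from compactness and density arguments and is not explicit. The controls need not be divergence-free, and those in Theorem~\ref{thm:exact} are not claimed to be finite-dimensional. Domains with boundary are not treated.
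\end{rmrk}

\subsection{Description of the approach}

Our starting point is the idea of Rissel \cite{Rissel}. He constructs a finite-dimensional family of flows that are irrotational outside $\omega$, and hence can be sustained by finitely many localized forces. These flows carry each part of the domain into $\omega$, stir it there so that a few sources feed all frequencies, and are then run backwards. After the scaling of Coron's return method \cite{Coron}, the forced unknown has moved to its target and the other unknown has been restored by the time reversal.

In \cite{Rissel}, the transported temperature is forced and the velocity is restored. We exchange these roles. If a fast flow acts on the velocity by a linear operator $W$ and on the magnetic field by a push-forward $\Phi_*$, then a short impulse $e\in\mathscr{D}(\omega)$ placed between the reversed flow and the flow itself gives
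\begin{equation}\label{loop}
(u,B)\longmapsto(W^{-1}u,\Phi_*^{-1}B)\longmapsto(W^{-1}u+Pe,\Phi_*^{-1}B)\longmapsto(u+WPe,B).
\end{equation}
The operator $W$ contains the nonlocal stretching term that is avoided in \cite{Rissel}, so characteristics give no formula for it. We show instead that finitely many impulses suffice by an inequality involving two Sobolev norms (Theorem~\ref{thm:finite}). Similar uses of symbol calculus are familiar from the theory of transfer operators; see, e.g., \cite{DD}.

By frequent resets, the velocity then becomes a free control in the induction equation. A helical wave $w$ with phase $N\theta$ and amplitude of order $N^{1/2}$ induces a magnetic wave $b$ of order $N^{-1/2}$. Wherever $B\cdot\nabla\theta\neq0$, the product $w\times b$ is a non-oscillating electromotive force parallel to $\nabla\theta$. This is the $\alpha$-effect of Parker \cite{Parker} and of Steenbeck, Krause, and R\"adler \cite{SKR}; rigorous treatments include \cite{Roberts,GV}. Since $\curl(\rho^2\nabla\theta)$ is orthogonal to $\nabla\theta$, such a force can change $B$ by an arbitrarily large amount and preserve the condition $B\cdot\nabla\theta\neq0$. This observation makes the argument global.

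For exact controllability, we control the linearized system with a fictitious magnetic source and then imitate that source by helical waves. One such step reduces an error $\eps$ to $\eps^{1+\gamma}$, and infinitely many steps fit into a short time. The scheme combines fictitious controls (cf.~\cite{CL}), second-order expansions \cite{CC}, the time iteration of \cite{LR}, and the cancellation of errors by quadratic interactions of waves known from convex integration \cite{DLS}.

\subsection{Literature}

Local exact controllability to trajectories for viscous and resistive MHD, with controls in both equations, was proved by Barbu, Hav\^arneanu, Popa, and Sritharan \cite{BHPS,HPS} and by Badra \cite{Badra}. Global approximate controllability was studied by Galan \cite{Galan} on $\T^3$ and by Rissel and Wang \cite{RW} in domains with Navier boundary conditions. For ideal MHD we refer to \cite{KNV,Rissel2,KO}, and for Runge approximation in the linearized resistive system to \cite{HS}. The closest work with respect to the type of control is that of Tao, Yao, and Yin \cite{TYY}, which is local and two-dimensional.

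For the induction equation alone, with a freely chosen velocity on all of $\T^3$ and small resistivity, Rowan \cite{Rowan} used control arguments to make any nonzero seed field of zero average grow exponentially. His velocities obey bounds that are uniform in the resistivity. We have no such bounds, but Theorem~\ref{thm:kinematic} prescribes the whole field.

For the Navier--Stokes system without boundary, global exact controllability by localized forces is due to Coron and Fursikov \cite{CF} and to Fursikov and Imanuvilov \cite{FI99}. Theorem~\ref{thm:exact} shows that the same kind of force also controls the magnetic field. Controllability by finite-dimensional forces goes back to Agrachev and Sarychev \cite{AS}; see \cite{GHHM} for a general framework and \cite{BDP} for scalar equations on manifolds. Forces that are both finite-dimensional and localized were asked for in \cite{Agrachev}, approached in \cite{NR}, and obtained for the planar Boussinesq system in \cite{Rissel}.

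\section{Strong solutions and unique continuation}\label{sec:prelim}

With $y=(u,B)$ and $D=\operatorname{diag}(\nu,\kappa)$, the system \eqref{MHD} reads
\[
\partial_ty-D\Delta y=Q(y,y)+(Pf+P\xi,0),
\]
where $Q$ is the symmetric bilinear map with $Q(y,y)=(P\dv(B\otimes B-u\otimes u),\curl(u\times B))$. The usual product estimates and the embeddings $H^2\subset L^\infty$ and $L^1\subset H^{-2}$ give, for $m\geq2$,
\begin{equation}\label{Q}
\begin{gathered}
\|Q(y,y')\|_{m-1}\lesssim\|y\|_m\|y'\|_2+\|y\|_2\|y'\|_m,\\
\|Q(y,y')\|_{-1}\lesssim\|y\|_2\|y'\|_0,\qquad \|Q(y,y')\|_{-3}\lesssim\|y\|_0\|y'\|_0.
\end{gathered}
\end{equation}
The first bound yields the following standard facts.
\begin{enumerate}
\item[(S1)] For $y(0)\in X^2$ and $\xi\in L^2H^1$, there is a unique local solution, which continues as long as $\|y\|_2$ stays bounded. For fixed $\xi$ and $T$, the initial states whose solutions exist on $[0,T]$ form an open subset of $X^2$, and the solution map from this set into $C^0([0,T];X^2)$ is continuous. If $y(0)\in X^m$ and $\xi\in L^2H^{m-1}$, then $y\in C^0([0,T];X^m)$.
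\item[(S2)] Solutions with $\xi=0$ are smooth for $t>0$. Their time-$t$ map $S_t$ is, for $t>0$, continuous from its domain in $X^2$ into every $X^m$.
\end{enumerate}

The next lemma is a consequence of the Carleman estimate of Fursikov and Imanuvilov \cite{FI96}. Because we need it on a manifold and allow $c_i=0$, a proof is included in Appendix~\ref{app}.

\begin{lmm}\label{lem:carleman}
Let $\omega_0\subset M$ be open and nonempty, $c_1,\dots,c_n\in\R$, and $C_0>0$. There are $\tau_0,C>0$ such that, for $0<\tau\leq\tau_0$, all smooth vector fields $q_1,\dots,q_n$ on $M\times[0,\tau]$ with
\[
|c_i\partial_tq_i+\Delta q_i|\leq C_0\sum_{j=1}^n(|q_j|+|\nabla q_j|),\qquad i=1,\dots,n,
\]
satisfy
\[
\sum_{i=1}^n\int_{\tau/4}^{3\tau/4}\|q_i\|_0^2\,dt\leq e^{C/\tau^2}\sum_{i=1}^n\int_0^\tau\!\!\int_{\omega_0}|q_i|^2\,dx\,dt.
\]
\end{lmm}

\begin{lmm}\label{lem:nonzero}
Let $(u,B)\in C^0([0,T];X^2)\cap L^2((0,T);X^3)$ satisfy the induction equation. Then $B(t)=0$ holds either for all $t\in[0,T]$ or for none. In the second case, if $u$ and $B$ are smooth for $t>0$, then $B$ vanishes on no nonempty open subset of $M\times(0,T)$.
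\end{lmm}

\begin{proof}
We follow the backward uniqueness argument of \cite{BT}. One has $\partial_tB+\kappa\Lambda^2B=F$ with $\|F\|_0\lesssim\|B\|_1$. On each interval where $B\neq0$, the quotient $\lambda=\|B\|_1^2/\|B\|_0^2$ satisfies $\lambda'\leq\|F\|_0^2/(2\kappa\|B\|_0^2)\lesssim\lambda$, and $|(\log\|B\|_0^2)'|\lesssim\lambda$. Thus $B$ cannot reach zero, and by the energy estimate it cannot leave zero. If a smooth $B$ vanishes on an open subset of $M\times(0,T)$, then Lemma~\ref{lem:carleman} with $q_1=B$ and $c_1=-1/\kappa$, applied on a short time interval, gives $B(t)=0$ for some $t$.
\end{proof}

\section{Localized sources for linearized Euler flows}\label{sec:euler}

For $U\in V^\infty$ and divergence-free $v$, the linearized Euler operator is
\begin{equation}\label{L}
L_Uv=P(\nabla_Uv+\nabla_vU)=P(\curl v\times U+\curl U\times v)=[U,v]+2P\nabla_vU.
\end{equation}
We use the last expression to define $L_U$ on all vector fields. It is the sum of $\nabla_U$ and a pseudodifferential operator of order zero, and $\dv L_Uv=U\cdot\nabla\dv v$. Therefore, $W_U(t)=e^{-tL_U}$ is a strongly continuous group on each $H^s$, $s\in\R$, and it leaves $V^s$ invariant.

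Given $g_1,\dots,g_n\in\mathscr{D}(\omega)$, set $U_i=Pg_i$. Then $\curl U_i=\curl g_i$ has compact support in $\omega$. Let $\cG$ be the group generated, under composition in each component, by the pairs
\[
(W_{U_i}(t),\Phi^{U_i}_t),\qquad t\in\R,\quad i=1,\dots,n.
\]
For a subspace $E\subset\mathscr{D}(\omega)$, define
\[
\cR(E)=\spn\{WPe \mid (W,\Phi)\in\cG,\ e\in E\}\subset V^\infty.
\]
This space is invariant under every $W$ occurring in $\cG$.

\subsection{Flushing and stirring profiles}

\begin{lmm}\label{lem:profiles}
The fields $g_1,\dots,g_n$ can be chosen so that the maps $\widehat\Phi$, $(W,\Phi)\in\cG$, act transitively on the nonzero covectors of $M$.
\end{lmm}

\begin{proof}
\emph{Step 1. Flushing.} For each $x\in M$, the map $g\mapsto(Pg)(x)$ sends $\mathscr{D}(\omega)$ onto $T_xM$. Otherwise, there is $c\in T_xM\setminus\{0\}$ for which the distribution $P(c\delta_x)=c\delta_x-\nabla h$ vanishes in $\omega$. Here $\Delta h=\dv(c\delta_x)$, so $h$ is harmonic on the connected set $M\setminus\{x\}$ and locally constant on $\omega\setminus\{x\}$. By unique continuation for harmonic functions \cite{Aronszajn}, $h$ is constant on $M\setminus\{x\}$. Up to this constant, $h$ is a finite combination of $\delta_x$ and its derivatives. Hence $\Delta h$ is zero or has order at least two, whereas $\dv(c\delta_x)$ has order one. This is a contradiction.

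By compactness, finitely many fields $U_i=Pg_i$ span every tangent space. The inverse function theorem shows that the group generated by their flows has open orbits. As $M$ is connected, this group is transitive on $M$.

\emph{Step 2. Stirring.} Near a point $x_0\in\omega$, take coordinates centered at $x_0$ in which the volume form is the standard one. For a traceless matrix $A$, the field $x\mapsto Ax$ is a Euclidean curl. Cutting off its potential gives a divergence-free $g=Pg\in\mathscr{D}(\omega)$ whose flow fixes $x_0$ and has there the differential $e^{tA}$. We add these fields to the list for $A$ in a basis of $\mathfrak{sl}_3(\R)$. The matrices $e^{tA}$ generate $\mathrm{SL}_3(\R)$, which is transitive on the nonzero covectors at $x_0$. Together with Step~1, this proves the lemma.
\end{proof}

From now on, $g_1,\dots,g_n$ and $\cG$ are fixed as in Lemma~\ref{lem:profiles}.

\begin{lmm}\label{lem:flush}
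The space $\cR(\mathscr{D}(\omega))$ is dense in $V^s$ for every $s\geq0$.
\end{lmm}

\begin{proof}
Let $\mathscr{N}\subset V^{-s}$ be its annihilator. Each $\varphi\in\mathscr{N}$ vanishes in $\omega$, since $\langle\varphi,e\rangle=\langle\varphi,Pe\rangle=0$ for $e\in\mathscr{D}(\omega)$. Let $U=U_i$ and $\varphi(t)=W_U(t)^*\varphi\in\mathscr{N}$, the adjoint being taken in the duality between $V^s$ and $V^{-s}$. For every smooth field $v$, \eqref{L} gives
\[
\frac{d}{dt}\langle\varphi(t),v\rangle=-\langle\varphi(t),L_UPv\rangle=-\langle\varphi(t),\curl v\times U\rangle-\langle\varphi(t),\curl U\times Pv\rangle.
\]
The last term is zero because $\curl U\times Pv\in\mathscr{D}(\omega)$. Thus $\partial_t\varphi=-\curl(U\times\varphi)=[U,\varphi]$, that is, $\varphi(t)=(\Phi^U_{-t})_*\varphi$. Consequently, $\Phi_*\mathscr{N}\subset\mathscr{N}$ for all $(W,\Phi)\in\cG$, and $\varphi$ vanishes on each set $\Phi^{-1}(\omega)$. These sets cover $M$, so $\varphi=0$.
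\end{proof}

\subsection{Reduction to finitely many sources}

We use the standard calculus of classical pseudodifferential operators \cite{Taylor}. In particular, if $A$ has order zero and the norm of its principal symbol is everywhere less than $c$, then
\begin{equation}\label{garding}
\|Av\|_0\leq c\|v\|_0+C\|v\|_{-1}.
\end{equation}

\begin{lmm}\label{lem:egorov}
Let $(W,\Phi)\in\cG$, and let $\Psi$ have order zero and a scalar principal symbol $\psi$ with values in $[0,1]$. Assume that $|(d\Phi_x)^{-\top}k|\leq|k|/2$ on $\supp\psi$. Then, for all $s\geq1$,
\[
\|WP\Psi v\|_s\leq2^{1-s}\|W\|_{\mathcal{L}(H^0)}\|v\|_s+C_s\|v\|_{s-1}.
\]
\end{lmm}

\begin{proof}
We first recall Egorov's theorem in the form needed here. If $A$ has order $s$ and a scalar principal symbol $a$, there is $\widetilde A$ with principal symbol $a\circ\widehat\Phi$ such that $AW-W\widetilde A$ is bounded from $H^{s-1}$ to $H^0$. By induction, it suffices to consider $W=W_U(t)$. Take a smooth family $A(\sigma)$ with principal symbols $a\circ\widehat\Phi^U_{t-\sigma}$ and $A(t)=A$. These symbols are scalar, so the commutator of $A(\sigma)$ with the order zero part of $L_U$ has order $s-1$. The principal symbols of $A'(\sigma)$ and $[\nabla_U,A(\sigma)]$ cancel. Hence the middle factor in
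\[
AW-WA(0)=\int_0^tW_U(t-\sigma)\big(A'(\sigma)+[L_U,A(\sigma)]\big)W_U(\sigma)\,d\sigma
\]
has order $s-1$, as required.

For $A=\Lambda^s$, we obtain $\|WP\Psi v\|_s\leq\|W\|_{\mathcal{L}(H^0)}\|\widetilde AP\Psi v\|_0+C_s\|v\|_{s-1}$. The principal symbol of $\widetilde AP\Psi\Lambda^{-s}$ has norm at most $2^{-s}$, and \eqref{garding} concludes the proof.
\end{proof}

\begin{thrm}\label{thm:finite}
There is a finite-dimensional space $E\subset\mathscr{D}(\omega)$ such that $\cR(E)$ is dense in $V^2$.
\end{thrm}

\begin{proof}
\emph{Step 1. High frequencies.} By Lemma~\ref{lem:profiles} and the compactness of the unit cosphere bundle, there are finitely many $(W_j,\Phi_j)\in\cG$ and operators $\Psi_j$ that satisfy the hypotheses of Lemma~\ref{lem:egorov} and $\sum_j\Psi_j=I$. They do not depend on $s$. Each divergence-free $v$ decomposes as
\[
v=\sum_jW_j^{-1}v_j,\qquad v_j=W_jP\Psi_jv.
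\]
Put $K_j=\|W_j^{-1}\|_{\mathcal{L}(V^2)}$ and fix $s\geq2$ with $2^{1-s}\sum_jK_j\|W_j\|_{\mathcal{L}(H^0)}\leq1/4$. Let $\pi_\lambda$ be the spectral projection of $\Lambda$ in $V^0$ for the eigenvalues not exceeding $\lambda$. If $\pi_\lambda v=0$, then $\|v\|_{s-1}\leq\lambda^{-1}\|v\|_s$. By Lemma~\ref{lem:egorov}, we can therefore fix $\lambda$ such that
\begin{equation}\label{high}
\sum_jK_j\|v_j\|_s\leq\tfrac12\|v\|_s\qquad\text{for all }v\in V^s\text{ with }\pi_\lambda v=0.
\end{equation}

\emph{Step 2. Low frequencies.} The range of $\pi_\lambda$ is finite-dimensional. Applying Lemma~\ref{lem:flush} to a basis of it, we find a finite-dimensional $E\subset\mathscr{D}(\omega)$ with
\begin{equation}\label{low}
\dist_{V^s}(v,\cR(E))\leq\tfrac14\|v\|_s\qquad\text{whenever }\pi_\lambda v=v.
\end{equation}

\emph{Step 3. Absorption.} The seminorm $q(v)=\dist_{V^2}(v,\cR(E))$ vanishes on $\cR(E)$. The invariance of $\cR(E)$ gives $q(W_j^{-1}v)\leq K_jq(v)$. Let $d\in[0,1]$ be the least number such that $q(v)\leq d\|v\|_s$ for all $v\in V^s$. Then also $q(v)\leq d\dist_{V^s}(v,\cR(E))$, and \eqref{low} and \eqref{high} imply
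\[
q(v)\leq q(\pi_\lambda v)+q(v-\pi_\lambda v)\leq\tfrac d4\|v\|_s+\tfrac d2\|v\|_s.
\]
Thus $d\leq3d/4$, so $d=0$. Since $V^s$ is dense in $V^2$, the theorem follows.
\end{proof}

\section{The induction equation controlled by its drift}\label{sec:induction}

\subsection{Helical waves}

Let $I$ be a compact interval and $\Bb$ a smooth divergence-free field on $M\times I$. Consider finitely many closed coordinate balls $\mathcal{O}_j\subset M$, not necessarily distinct, and functions $\theta_j$, smooth near $\mathcal{O}_j$, such that
\begin{equation}\label{phases}
\beta_j:=\Bb\cdot\nabla\theta_j\neq0\ \text{ on }\mathcal{O}_j\times I,\qquad \nabla(\theta_j\pm\theta_l)\neq0\ \text{ on }\mathcal{O}_j\cap\mathcal{O}_l\ \text{ for }j\neq l.
\end{equation}
Both conditions are meant pointwise. Let $\rho_j$ be smooth real functions on $M\times I$ supported in $\operatorname{int}(\mathcal{O}_j)\times I$, and set $|\rho|=\max_j\|\rho_j\|_{C^{10}(M\times I)}$.

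\begin{lmm}\label{lem:waves}
For each $N\geq1$, there are smooth fields $w$ and $b$ that are curls, are supported in $\bigcup_j\supp\rho_j$, and satisfy at each time
\begin{align}
\|w\|_s+\|\partial_tw\|_s+N\|b\|_s+\|R\|_s&\lesssim N^{s+1/2}|\rho|&&(|s|\leq7),\label{w1}\\
\Big\|w\times b-\sum_j\rho_j^2\nabla\theta_j\Big\|_s&\lesssim N^s|\rho|^2&&(-1\leq s\leq0),\label{w2}
\end{align}
where $R=\partial_tb-\kappa\Delta b-\curl(w\times\Bb)$. Moreover, for all $Y,Z\in H^{1/2}$,
\begin{equation}\label{w3}
|\langle w\times Z,Y\rangle|\lesssim|\rho|\big(\|Z\|_{1/2}\|Y\|_0+\|Z\|_0\|Y\|_{1/2}\big).
\end{equation}
The constants do not depend on $N$ or on the $\rho_j$.
\end{lmm}

\begin{proof}
If $q$ is supported in a fixed compact set on which $\nabla\theta$ does not vanish, then
\begin{equation}\label{osc}
\|qe^{iN\theta}\|_s\lesssim N^s\|q\|_{C^7},\qquad|s|\leq7.
\end{equation}
This follows by differentiation for $s=7$, by integration by parts for $s=-7$, and by interpolation in between.

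Fix $j$ and omit it from the notation. On $\mathcal{O}$, choose an oriented orthonormal frame with $e_3=\nabla\theta/|\nabla\theta|$. Put $\sigma=-\operatorname{sign}\beta$ and $n=e_1+i\sigma e_2$, so that $ie_3\times n=\sigma n$. For a function $a$ supported in the interior of $\mathcal{O}$, define
\[
\mathcal{C}(a)=\frac{\sigma}{N}\curl\Big(\frac{an}{|\nabla\theta|}e^{iN\theta}\Big)=\Big(an+\frac\sigma N\curl\frac{an}{|\nabla\theta|}\Big)e^{iN\theta}.
\]
We take $w=\sum_jw_j$ and $b=\sum_jb_j$, where
\[
w_j=N^{1/2}\re\mathcal{C}(a),\qquad b_j=N^{-1/2}\re\mathcal{C}\Big(\frac{ia\beta}{\kappa|\nabla\theta|^2}\Big),\qquad a=\rho_j\Big(\frac{\kappa|\nabla\theta|^3}{|\beta|}\Big)^{1/2}.
\]
The terms of order $N^{3/2}$ in $-\kappa\Delta b_j$ and in $\curl(w_j\times\Bb)=\nabla_{\Bb}w_j-\nabla_{w_j}\Bb$ both equal $N^{3/2}\re(ia\beta ne^{iN\theta})$. They cancel in $R$. Hence $w$, $\partial_tw$, $Nb$, and $R$ are sums of terms $N^{1/2}\re(qe^{iN\theta_j})$, where $q$ contains at most three derivatives of $\rho_j$ and $\|q\|_{C^7}\lesssim|\rho|$. Now \eqref{osc} gives \eqref{w1}.

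Since $\re(ne^{iN\theta})\times\re(ine^{iN\theta})=-\sigma e_3$, we have, uniformly on $M\times I$,
\[
w_j\times b_j=\frac{a^2|\beta|}{\kappa|\nabla\theta|^2}e_3+O(N^{-1}|\rho|^2)=\rho_j^2\nabla\theta_j+O(N^{-1}|\rho|^2).
\]
For $j\neq l$, the product $w_j\times b_l$ oscillates with the phases $N(\theta_j\pm\theta_l)$ and has amplitudes of size $O(|\rho|^2)$ in $C^7$. Thus \eqref{phases} and \eqref{osc} give \eqref{w2}.

For \eqref{w3}, use a partition of unity subordinate to charts in which $\theta_j$ is the first coordinate. The claim reduces to
\[
N^{1/2}\Big|\int_{\R^3}e^{iNx_1}FG\,dx\Big|\lesssim\|F\|_{H^{1/2}}\|G\|_{L^2}+\|F\|_{L^2}\|G\|_{H^{1/2}}.
\]
This follows from Plancherel's theorem, because $N^{1/2}\leq|k|^{1/2}+|k'|^{1/2}$ whenever $|k+k'|=N$.
\end{proof}

\subsection{Controllability of the magnetic field}

\begin{thrm}\label{thm:kinematic}
Let $B_0,B_1\in V^\infty$ with $B_0\neq0$ and $\Pi B_0=\Pi B_1$, and let $\eps>0$. There are $\tau\in(0,\eps)$ and a divergence-free field $w$ on $M\times[0,\tau]$, smooth except for two jumps in time, such that the solution of
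\begin{equation}\label{kin}
\partial_tB-\kappa\Delta B=\curl(w\times B),\qquad B(0)=B_0,
\end{equation}
satisfies $\|B(\tau)-B_1\|_2<\eps$.
\end{thrm}

\begin{proof}
Fix $\tau_1\in(0,\eps/3)$ with $\|e^{\kappa\tau_1\Delta}B_1-B_1\|_2<\eps/2$. We shall end with a stage of length $\tau_1$ on which $w=0$. Since $e^{\kappa\tau_1\Delta}$ is bounded from $H^{-3}$ to $H^2$, it suffices to come arbitrarily close to $B_1$ in $H^{-3}$ in time less than $2\eps/3$.

\emph{Step 1. Spreading the seed field.} For each ball in $M$, the times $t>0$ at which $e^{\kappa t\Delta}B_0$ vanishes on that ball form a closed set. This set has empty interior by Lemma~\ref{lem:nonzero}. Using a countable basis of balls and Baire's theorem, we find $\tau_2\in(0,\eps/3)$ such that $B_*=e^{\kappa\tau_2\Delta}B_0$ is nonzero at each point of a dense set $\Omega\subset M$. We take $w=0$ up to time $\tau_2$ and then restart the clock.

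\emph{Step 2. The electromotive force.} Write $B_1-B_*=\curl A_1$ with smooth $A_1$. Finite sums $\sum_jc_j\delta_{x_j}$, with distinct $x_j\in\Omega$ and $c_j\in T_{x_j}M$, are dense in $H^{-2}$, because an element of $H^2\subset C^0$ that annihilates them is zero. Choose such a sum close to $A_1$. After a perturbation, we may assume $c_j\cdot B_*(x_j)\neq0$. Take functions $\theta_j$ with $\nabla\theta_j(x_j)=c_j$, and disjoint closed balls $\mathcal{O}_j$ around $x_j$ on which $B_*\cdot\nabla\theta_j$ does not vanish. Let $\varrho_j$ be smooth, with $\int_M\varrho_j^2\,dx=1$ and with support shrinking to $x_j$. Since $H^2\subset C^{1/2}$, we have $\varrho_j^2\nabla\theta_j\to c_j\delta_{x_j}$ in $H^{-2}$. Hence the field
\[
A=\sum_j\varrho_j^2\nabla\theta_j
\]
can be fixed so that $\|B_*+\curl A-B_1\|_{-3}$ is as small as we wish. On $\mathcal{O}_j$, it satisfies
\begin{equation}\label{orth}
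\nabla\theta_j\cdot\curl A=\nabla\theta_j\cdot\big(\nabla(\varrho_j^2)\times\nabla\theta_j\big)=0.
\end{equation}

For $h\in(0,\eps/3)$, let $\Bb$ solve $\partial_t\Bb-\kappa\Delta\Bb=h^{-1}\curl A$ on $I=[0,h]$ with $\Bb(0)=B_*$. By Duhamel's formula, $\Bb(t)=B_*+(t/h)\curl A+O(h)$ in $H^2$, uniformly on $I$. In view of \eqref{orth}, we can fix $h$ so small that \eqref{phases} holds and $\Bb(h)$ is as close to $B_*+\curl A$ as we wish.

\emph{Step 3. Realization by waves.} Apply Lemma~\ref{lem:waves} with $\rho_j=h^{-1/2}\varrho_j$, and let $B$ solve the equation in \eqref{kin} on $I$ with $B(0)=B_*$. The difference $Z=B-\Bb-b$ satisfies
\[
\partial_tZ-\kappa\Delta Z=\curl(w\times Z)+F,\qquad F=\curl(w\times b-h^{-1}A)-R,\qquad Z(0)=-b(0).
\]
By \eqref{w1} and \eqref{w2}, we have $\|Z(0)\|_{-1/2}+\|F\|_{-3/2}\lesssim N^{-1/2}$. We test the equation with $\Lambda^{-1}Z$ and use \eqref{w3} with $Y=\curl\Lambda^{-1}Z$. This gives
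\[
\frac12\frac{d}{dt}\|Z\|_{-1/2}^2+\kappa\|Z\|_{1/2}^2\leq\kappa\|Z\|_{-1/2}^2+C\|Z\|_0\|Z\|_{1/2}+\|F\|_{-3/2}\|Z\|_{1/2},
\]
with $C$ independent of $N$. As $\|Z\|_0^2\leq\|Z\|_{-1/2}\|Z\|_{1/2}$, the inequalities of Young and Gr\"onwall yield $\|Z(h)\|_{-1/2}\lesssim N^{-1/2}$. Since also $\|b(h)\|_{-1/2}\lesssim N^{-1}$, we conclude that $B(h)\to\Bb(h)$ in $H^{-1/2}$ as $N\to\infty$.
\end{proof}

\section{The coupled system and conclusion of Theorem~\ref{thm:approx}}\label{sec:nonlinear}

With $E$ from Theorem~\ref{thm:finite}, the control space is
\[
\cF=E+\spn\{g_i,\ \curl\curl g_i,\ \curl g_i\times U_i\mid i=1,\dots,n\}\subset\mathscr{D}(\omega).
\]
For $y,y'\in X^\infty$, we write $y\reach y'$ if, for each $\eps>0$, there are $\delta\in(0,\eps)$ and $\xi\in L^2((0,\delta);\cF)$ such that the solution issued from $y$ exists on $[0,\delta]$ and ends within distance $\eps$ of $y'$ in $X^2$. For fixed $y$, the set of such $y'$ is closed in $X^\infty$ for the norm $\|\cdot\|_2$.

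We use the customary concatenation principle (cf.~\cite{GHHM}). The endpoint of a finite chain of steps $\reach$ and uncontrolled evolutions can be approximated arbitrarily well by one controlled solution, whose duration exceeds that of the uncontrolled parts by an arbitrarily small amount. To see this, choose the controls from the last step to the first and apply (S1). In particular, $\reach$ is transitive.

\begin{lmm}\label{lem:scaling}
For $(u_0,B_0)\in X^\infty$, $e\in E$, and $(W,\Phi)\in\cG$, one has
\[
(u_0,B_0)\reach(u_0+Pe,B_0),\qquad(u_0,B_0)\reach(Wu_0,\Phi_*B_0).
\]
\end{lmm}

\begin{proof}
Fix $i$ and $a\in C_c^\infty((0,1))$. On $[0,\delta]$, we use the $\cF$-valued control
\[
\xi(\delta t)=\delta^{-2}\big(a'(t)g_i+a(t)^2\curl g_i\times U_i\big)+\delta^{-1}\big(\nu a(t)\curl\curl g_i+e\big),\qquad t\in[0,1].
\]
Write $u(\delta t)=\delta^{-1}a(t)U_i+v(t)$ and $B(\delta t)=b(t)$. We have $-\Delta U_i=\curl\curl g_i$ and $P\nabla_{U_i}U_i=P(\curl g_i\times U_i)$. Thus \eqref{MHD} is equivalent to the following problem for $Y=(v,b)$:
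\[
\partial_tY+a(t)\big(L_{U_i}v,[U_i,b]\big)-(Pe,0)=\delta\big(D\Delta Y+Q(Y,Y)+(Pf,0)\big),\qquad Y(0)=(u_0,B_0).
\]
Let $Y^0$ be the smooth solution of the linear problem obtained for $\delta=0$, and put $r=Y-Y^0$. The energy estimate in $X^2$ and \eqref{Q} give, for $\delta\leq1$ and constants $c,C>0$ independent of $\delta$,
\[
\frac{d}{dt}\|r\|_2^2+c\delta\|r\|_3^2\leq C\|r\|_2^2+C\delta(1+\|r\|_2^2)\|r\|_3.
\]
As long as $\|r\|_2\leq1$, it follows that $\frac{d}{dt}\|r\|_2^2\lesssim\|r\|_2^2+\delta$. Since $r(0)=0$, for small $\delta$ the solution exists on the whole interval and $\|r(1)\|_2\lesssim\delta^{1/2}$. Hence $(u_0,B_0)\reach Y^0(1)$.

The choice $a=0$ proves the first assertion. The choice $e=0$ gives $Y^0(1)=(W_{U_i}(t_0)u_0,(\Phi^{U_i}_{t_0})_*B_0)$, where $t_0=\int_0^1a\,dt$ is arbitrary. This is the second assertion for the generators of $\cG$, and transitivity gives the general case.
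\end{proof}

\begin{crllr}\label{cor:reset}
For all $u,u',B\in V^\infty$, one has $(u,B)\reach(u',B)$.
\end{crllr}

\begin{proof}
By Lemma~\ref{lem:scaling}, each arrow in \eqref{loop} is a step $\reach$ when $e\in E$. Repeating this loop gives $(u,B)\reach(u+v,B)$ for all $v\in\cR(E)$. It remains to use Theorem~\ref{thm:finite}.
\end{proof}

\begin{thrm}\label{thm:quick}
Let $(u_0,B_0),(u_1,B_1)\in X^\infty$ with $B_0\neq0$ and $\Pi B_0=\Pi B_1$. Then $(u_0,B_0)\reach(u_1,B_1)$.
\end{thrm}

\begin{proof}
Given $\eps>0$, take $\tau$ and $w$ from Theorem~\ref{thm:kinematic}, and denote the solution of \eqref{kin} by $B^w$. Partition $[0,\tau]$ into intervals of length at most $h$ on which $w$ is smooth. Let $(u,B)$ solve \eqref{MHD} with $\xi=0$ on each of these intervals, where $B$ is continuous, $B(0)=B_0$, and $u$ is reset to the value of $w$ at the start of each interval. The differences $r=u-w$ and $Z=B-B^w$ satisfy
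\begin{align*}
\partial_tr-\nu\Delta r&=P(f+\nabla_BB-\nabla_uu)-\partial_tw+\nu\Delta w,\\
\partial_tZ-\kappa\Delta Z&=\curl(w\times Z+r\times B).
\end{align*}
As long as $\|r\|_2+\|Z\|_2\leq1$, the right-hand sides are bounded in $H^1$ by $C$ and by $C(\|Z\|_2+\|r\|_2)$, with $C$ independent of $h$. Therefore,
\[
\frac{d}{dt}\|r\|_2^2\lesssim1,\qquad\frac{d}{dt}\|Z\|_2^2\lesssim\|Z\|_2^2+\|r\|_2^2.
\]
Since $r$ vanishes at the start of each interval, we obtain $\|r\|_2^2\lesssim h$ and then $\|Z\|_2^2\lesssim h$. For small $h$, the construction thus continues up to time $\tau<\eps$, and $\|B(\tau)-B_1\|_2<\eps$. Finally, we reset the velocity to $u_1$. Each reset is a step $\reach$ by Corollary~\ref{cor:reset}, so the concatenation principle concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
By density, we may assume that $y_1=(u_1,B_1)$ is smooth. By (S1) and (S2), there are $\sigma\in(0,T)$ and a neighborhood $\mathcal{U}$ of $y_1$ in $X^2$ such that $S_\sigma$ is defined on $\mathcal{U}$ and $\|S_\sigma y-y_1\|_m<\eps$ for all $y\in\mathcal{U}$. It suffices to be in $\mathcal{U}$ at time $T'=T-\sigma$. Choose $\sigma'>0$ and a neighborhood $\mathcal{U}'$ of $y_1$ such that $S_t\mathcal{U}'\subset\mathcal{U}$ for $0\leq t\leq\sigma'$.

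After a short uncontrolled stage, the state is smooth. Under $\cF$-valued controls it remains smooth, $\Pi B$ is conserved, and $B$ stays nonzero by Lemma~\ref{lem:nonzero}. Hence Theorem~\ref{thm:quick} applies at every later moment. We use it to enter $\mathcal{U}'$ before time $T'$. If the time left until $T'$ is at most $\sigma'$, we switch off the control and are done. Otherwise, we switch it off for a time $\sigma'$ and then return to $\mathcal{U}'$, again before $T'$. This procedure stops after finitely many rounds.
\end{proof}

\section{Exact controllability and conclusion of Theorem~\ref{thm:exact}}\label{sec:exact}

The implication from (i) to (ii) follows from Lemma~\ref{lem:nonzero} and the conservation of $\Pi B$. From now on, assume (ii) and write $\yb=(\ub,\Bb)$.

By (S2) and Lemma~\ref{lem:nonzero}, there is $(x_*,t_*)\in\omega\times(0,T)$ with $\Bb(x_*,t_*)\neq0$. Choose coordinates $(\theta_1,\theta_2,\theta_3)$ near $x_*$, a closed coordinate ball $\mathcal{O}\subset\omega$ around $x_*$, and an interval $I=[t_*,t^*]\subset(0,T)$ such that $\Bb\cdot\nabla\theta_j>0$ on $\mathcal{O}\times I$ for $j=1,2,3$. With
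\[
\theta_{j+3}=-2\theta_j\quad(j=1,2,3),\qquad\mathcal{O}_1=\dots=\mathcal{O}_6=\mathcal{O},
\]
the conditions \eqref{phases} hold. Fix also an open ball $\omega_0$ whose closure lies in the interior of $\mathcal{O}$.

In this section, $y=(u,B)-\yb$ denotes the deviation from the target. It takes values in $X_0^2$, where $X^s_0=\{(v,b)\in X^s\mid\Pi b=0\}$, and it solves
\begin{equation}\label{dev}
\partial_ty+\cA y=Q(y,y)+(P\xi,0),\qquad\cA y=-D\Delta y-2Q(\yb,y).
\end{equation}
As $\yb$ is smooth on $M\times I$, solutions of $\partial_tr+\cA r=F_1+F_2$ on a subinterval $[t_0,t_1]\subset I$ satisfy, for each $s\in\R$, the energy estimate
\begin{equation}\label{energy}
\|r\|_{L^\infty H^s}+\|r\|_{L^2H^{s+1}}\lesssim\|r(t_0)\|_s+\|F_1\|_{L^2H^{s-1}}+\|F_2\|_{L^1H^s}.
\end{equation}
The adjoint system obeys the same estimate backwards in time. All constants below are uniform over the subintervals of $I$.

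\subsection{The linearized problem with a fictitious control}

\begin{lmm}\label{lem:linear}
For small $\tau$, each $[t_0,t_0+\tau]\subset I$, and each $y_0\in X_0^0$, there is $G=(G_1,G_2,G_3)\in L^2(\omega_0\times(t_0,t_0+\tau))$, extended by zero, such that $\|G\|_{L^2}\leq e^{C/\tau^2}\|y_0\|_0$ and the solution of
\begin{equation}\label{lin}
\partial_ty+\cA y=(PG_1+\curl G_2,\ \curl G_3)
\end{equation}
with $y(t_0)=y_0$ vanishes at time $t_0+\tau$.
\end{lmm}

\begin{proof}
By \eqref{L}, the adjoint of $L_U$ on divergence-free fields is $L_U^*\varphi=-[U,\varphi]+P(\varphi\times\curl U)$. The adjoint system in $X^0_0$ is therefore
\begin{align*}
-\partial_t\varphi-\nu\Delta\varphi&=-L_{\ub}^*\varphi+P(\Bb\times\curl\psi),\\
-\partial_t\psi-\kappa\Delta\psi&=(P-\Pi)\big(L_{\Bb}^*\varphi+\curl\psi\times\ub\big).
\end{align*}
Consider a smooth solution. Taking the curl of both equations removes all projections. Moreover, $\curl[U,\varphi]=\nabla_U\curl\varphi+O(|\varphi|+|\nabla\varphi|)$ pointwise, and $\Delta\varphi=-\curl\curl\varphi$. Hence $(q_1,q_2,q_3)=(\varphi,\curl\varphi,\curl\psi)$ satisfies the hypothesis of Lemma~\ref{lem:carleman} with $(c_1,c_2,c_3)=(0,1/\nu,1/\kappa)$. Using $\|\psi\|_0\lesssim\|\curl\psi\|_0$ and the backward energy estimate, we obtain
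\[
\|(\varphi,\psi)(t_0)\|_0^2\leq e^{C/\tau^2}\int_{t_0}^{t_0+\tau}\!\!\int_{\omega_0}\big(|\varphi|^2+|\curl\varphi|^2+|\curl\psi|^2\big)\,dx\,dt.
\]
This is the observability inequality dual to the assertion.
\end{proof}

\subsection{Superlinear reduction of the error}

\begin{thrm}\label{thm:step}
There are $\gamma,\eps_*\in(0,1)$ with the following property. Let $0<\eps\leq\eps_*$, $\tau=|\log\eps|^{-1/4}$, and $[t_0,t_0+4\tau]\subset I$. If $y(t_0)\in X^2_0$ and $\|y(t_0)\|_2\leq\eps$, there is a smooth control $\xi$ with compact support in $\omega\times(t_0,t_0+4\tau)$ such that the solution of \eqref{dev} exists on $[t_0,t_0+4\tau]$ and
\[
\|\xi\|_{L^2H^1}+\|y\|_{L^\infty H^2}+\|y\|_{L^2H^3}\leq\eps^\gamma,\qquad\|y(t_0+4\tau)\|_2\leq\eps^{1+\gamma}.
\]
\end{thrm}

\begin{proof}
We shift time so that $t_0=0$, and we set
\[
\alpha=\tfrac1{1200},\qquad\ell=\eps^\alpha,\qquad N=\eps^{-1/10}.
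\]
We write $a\preceq a'$ if, for each $\lambda>0$, one has $a\leq\eps^{-\lambda}a'$ for all sufficiently small $\eps$, uniformly in the initial time and state. By the choice of $\tau$, we have $e^{C/\tau^2}\preceq1$ and $\tau^{-1}\preceq1$.

\emph{Step 1. A smooth fictitious control.} Let the linear system \eqref{lin} evolve from $y(0)$ without control on $[0,\tau]$, and apply Lemma~\ref{lem:linear} on $[\tau,2\tau]$. This gives a control $G$ with $\|G\|_{L^2}\preceq\eps$ for which the linear solution vanishes after time $2\tau$. Let $G^\ell$ be the mollification of $G$ at scale $\ell$ in the coordinates $(\theta_1,\theta_2,\theta_3,t)$. For small $\eps$, it is supported in $K\times[\tau/2,5\tau/2]$, where $K$ is a fixed compact subset of $\operatorname{int}(\mathcal{O})$. Moreover,
\begin{equation}\label{moll}
\|G^\ell\|_{L^2}\preceq\eps,\qquad\|G^\ell\|_{C^n}\preceq\ell^{-n-2}\eps\quad(0\leq n\leq10).
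\end{equation}
Let $y_L$ solve \eqref{lin} on $[0,4\tau]$ with the control $G^\ell$ and $y_L(0)=y(0)$. For a smooth adjoint solution $(\varphi,\psi)$, put $q=(\varphi,\curl\varphi,\curl\psi)$. Moving the mollifier onto $q$, we find
\[
|\langle y_L,(\varphi,\psi)\rangle(4\tau)|=\Big|\int_0^{4\tau}\langle G^\ell-G,q\rangle\,dt\Big|\lesssim\ell\|G\|_{L^2}\|q\|_{H^1(M\times(0,4\tau))}.
\]
The last norm is at most $C\|(\varphi,\psi)(4\tau)\|_3$. Together with \eqref{energy}, this gives
\begin{equation}\label{yL}
\|y_L\|_{L^\infty H^0}\preceq\eps,\qquad\|y_L(4\tau)\|_{-3}\preceq\eps^{1+\alpha}.
\end{equation}

\emph{Step 2. The mechanical control.} Write $G_3^\ell=\sum_{j=1}^3\zeta_j\nabla\theta_j$ and put $\vartheta=\ell^{-3}\eps$. By \eqref{moll}, $\|\zeta_j\|_{C^n}\leq\ell^{-n}\vartheta$ for $0\leq n\leq10$ and small $\eps$. Take a cutoff $\chi$ with compact support in $\operatorname{int}(\mathcal{O})\times(0,3\tau)$ that equals one on $\supp G^\ell$ and satisfies $\|\chi\|_{C^{10}}\preceq1$. Define
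\[
\rho_j=\chi(\zeta_j+2\vartheta)^{1/2},\qquad\rho_{j+3}=\chi\vartheta^{1/2},\qquad j=1,2,3.
\]
Since $\theta_{j+3}=-2\theta_j$ and $\zeta_j+2\vartheta\in[\vartheta,3\vartheta]$, we have
\[
\sum_{j=1}^6\rho_j^2\nabla\theta_j=G_3^\ell,\qquad|\rho|\preceq\ell^{-10}\vartheta^{1/2}\leq\ell^{-12}\eps^{1/2}=\eps^{0.49}.
\]
Let $z=(w,b)$ and $R$ be given by Lemma~\ref{lem:waves}. The control is
\[
\xi=G_1^\ell+\curl G_2^\ell+\partial_tw-\nu\Delta w+\nabla_{\ub}w+\nabla_w\ub-\nabla_{\Bb}b-\nabla_b\Bb+\nabla_ww-\nabla_bb.
\]
It is smooth and has compact support in $\omega\times(0,3\tau)$. By \eqref{moll} and \eqref{w1},
\[
\|\xi\|_{L^\infty H^1}+\|z\|_{L^\infty H^2}\preceq\ell^{-4}\eps+N^{7/2}|\rho|+N^5|\rho|^2\preceq\eps^{0.14}.
\]
The estimates \eqref{energy} with $s=2$ and \eqref{Q}, combined with a continuity argument, show that $y$ exists on $[0,4\tau]$ for small $\eps$ and that
\begin{equation}\label{crude}
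\|y\|_{L^\infty H^2}+\|y\|_{L^2H^3}\preceq\eps^{0.14}.
\end{equation}

\emph{Step 3. Estimates in weak norms.} The control $\xi$ cancels the entire residual of $z$ in the velocity equation. Since $Q(y,y)-Q(z,z)=Q(y+z,y-z)$, the remainder $r=y-y_L-z$ satisfies $r(0)=0$ and
\begin{gather*}
\partial_tr+\cA r=Q(y+z,y-z)+(0,F),\\
F=\curl(w\times b-G_3^\ell)+\curl(\ub\times b)-R.
\end{gather*}
For $-7\leq s\leq-2$, the bounds \eqref{w1} and \eqref{w2} give $\|F\|_s\lesssim N^{-1}|\rho|^2+N^{s+1/2}|\rho|$. In particular,
\[
\|F\|_{L^\infty H^{-2}}\preceq\eps^{0.64},\qquad\|F\|_{L^\infty H^{-7}}\preceq\eps^{1.08}.
\]
We first use \eqref{energy} with $s=-1$ and the second bound in \eqref{Q}:
\[
\|y-z\|_{L^2H^0}\lesssim\|y_L\|_{L^2H^0}+\|y+z\|_{L^\infty H^2}\|y-z\|_{L^2H^0}+\|F\|_{L^2H^{-2}}.
\]
By Step~2, the middle term can be absorbed. As $\|z\|_{L^\infty H^0}\lesssim N^{1/2}|\rho|\preceq\eps^{0.44}$, we obtain
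\[
\|y-z\|_{L^2H^0}\preceq\eps^{0.64},\qquad\|y+z\|_{L^2H^0}\preceq\eps^{0.44}.
\]
The third bound in \eqref{Q} now gives $\|Q(y+z,y-z)\|_{L^1H^{-3}}\preceq\eps^{1.08}$. Hence \eqref{energy} with $s=-6$ yields $\|r(4\tau)\|_{-6}\preceq\eps^{1.08}$. Because $z(4\tau)=0$, it follows from \eqref{yL} that
\begin{equation}\label{weak}
\|y(4\tau)\|_{-6}\preceq\eps^{1+\alpha}.
\end{equation}

\emph{Step 4. Return to the strong norm.} On $[3\tau,4\tau]$, we have $\xi=0$ and $\|y\|_2\leq1$. By \eqref{Q},
\[
\frac{d}{dt}\|y\|_m^2+c\|y\|_{m+1}^2\leq C_m\|y\|_m^2\qquad(m\geq2).
\]
Multiplying by $(t-3\tau)^{m-2}$ and arguing by induction on $m$, we get $\|y(4\tau)\|_m\lesssim\tau^{-(m-2)/2}\preceq1$ for each fixed $m$. Interpolation with \eqref{weak} gives
\[
\|y(4\tau)\|_2\preceq\eps^{(1+\alpha)(m-2)/(m+6)}.
\]
Fix $m$ so large that this exponent exceeds $1+\alpha/2$. In view of Step~2, the theorem holds with $\gamma=\alpha/2$.
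\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
It remains to deduce (i) from (ii). Define $\eps_{n+1}=\eps_n^{1+\gamma}$ and $\tau_n=|\log\eps_n|^{-1/4}$ for $n\geq0$. Then $\tau_n=(1+\gamma)^{-n/4}|\log\eps_0|^{-1/4}$. We can therefore fix $\eps_0\leq\eps_*$ so small that the times $t_0=t_*$, $t_{n+1}=t_n+4\tau_n$ converge to some $t_\infty<t^*$.

Theorem~\ref{thm:approx} provides a control on $[0,t_*]$ with $\|y(t_*)\|_2\leq\eps_0$. We then apply Theorem~\ref{thm:step} successively on the intervals $[t_n,t_{n+1}]$, obtaining $\|y(t_n)\|_2\leq\eps_n$ for all $n$. Since $\sum_n\eps_n^\gamma<\infty$, the resulting control belongs to $L^2((0,t_\infty);H^1)$, the deviation belongs to $L^2((0,t_\infty);X^3)$, and $\|y(t)\|_2\to0$ as $t\to t_\infty$. Extending $\xi$ and $y$ by zero to $[t_\infty,T]$ gives a solution of \eqref{MHD} on $[0,T]$ that coincides with $(\ub,\Bb)$ at time $T$.
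\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:carleman}}\label{app}

We follow the method of \cite{FI96}. Take the scalar products of the $q_i$ with finitely many smooth fields that span every tangent space. Since $\Delta$ has a scalar principal symbol, this reduces the lemma to scalar functions $q_i$ and the Laplace--Beltrami operator.

Let $\eta\colon M\to[0,1]$ be a Morse function whose critical points have been moved into $\omega_0$ by a diffeomorphism. For $\lambda\geq1$, define
\[
\sigma=\frac1{t(\tau-t)},\qquad\mu=\sigma e^{\lambda\eta},\qquad\phi=\mu-\sigma e^{2\lambda}.
\]
Let $(c,q)$ be one of the pairs $(c_i,q_i)$. The function $p=e^\phi q$ vanishes to infinite order at $t=0$ and $t=\tau$. We have $e^\phi(c\partial_t+\Delta)q=Sp+Ap$, where
\[
S=\Delta+|\nabla\phi|^2-c\,\partial_t\phi,\qquad A=c\,\partial_t-2\nabla\phi\cdot\nabla-\Delta\phi.
\]
Integration by parts over $M\times(0,\tau)$ gives
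\begin{align*}
2\iint Sp\,Ap&=\iint4\nabla^2\phi(\nabla p,\nabla p)+4\nabla^2\phi(\nabla\phi,\nabla\phi)p^2\\
&\qquad+\iint\big(c^2\partial_t^2\phi-\Delta^2\phi-4c\nabla\phi\cdot\nabla\partial_t\phi\big)p^2,\\
\iint\mu|\nabla p|^2&=-\iint\mu p\,Sp+\iint\big(\mu|\nabla\phi|^2-c\mu\,\partial_t\phi+\tfrac12\Delta\mu\big)p^2.
\end{align*}
Here $\nabla\phi=\lambda\mu\nabla\eta$ and $\nabla^2\phi=\lambda^2\mu\,d\eta\otimes d\eta+\lambda\mu\nabla^2\eta$. Furthermore, $\sigma\geq4/\tau^2$, $|\sigma'|\leq\tau\sigma^2$, and $|\sigma''|\leq3\tau^2\sigma^3$. Hence, for $\tau\leq\tau_0(\lambda)$, each of the functions $\partial_t^2\phi$, $\Delta^2\phi$, $\nabla\phi\cdot\nabla\partial_t\phi$, $\mu\,\partial_t\phi$, $\Delta\mu$, and $\mu^2$ is bounded in absolute value by $\mu^3$. With $C$ independent of $\lambda$ and $\tau$, it follows that
\begin{align*}
2\iint Sp\,Ap&\geq\iint\big(4\lambda^4|\nabla\eta|^4-C\lambda^3\big)\mu^3p^2-C\lambda\iint\mu|\nabla p|^2,\\
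\iint|Sp|^2&\geq\lambda^{3/2}\iint\mu|\nabla p|^2-C\lambda^{7/2}\iint\mu^3p^2.
\end{align*}
The sum of the left-hand sides is at most $\iint|Sp+Ap|^2$, and $|\nabla\eta|$ has a positive lower bound on $M\setminus\omega_0$. We fix a large $\lambda$ and return to $q$, obtaining
\[
\iint e^{2\phi}\big(\sigma|\nabla q|^2+\sigma^3q^2\big)\lesssim\iint e^{2\phi}|c\,\partial_tq+\Delta q|^2+\int_0^\tau\!\!\int_{\omega_0}e^{2\phi}\sigma^3q^2.
\]
Now sum over $i$. Since $\sigma\geq4/\tau^2$, the hypothesis allows us to absorb the first term on the right when $\tau$ is small. Finally, $-C\sigma\leq\phi\leq-\sigma$. Thus $e^{2\phi}\sigma^3$ is bounded on $M\times(0,\tau)$ and is at least $e^{-C/\tau^2}$ on $M\times(\tau/4,3\tau/4)$. This proves the lemma.\qed

\end{document}
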